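# Anchored Cubes and an Approximation Scheme for Robustly Learning Functions of Low-degree PTFs

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time approximation scheme for agnostically learning arbitrary Boolean functions of $m$ degree-$d$ polynomial threshold functions (PTFs) on the hypercube. For fixed $d$, $m$ and $\alpha>0$, the algorithm uses $\mathrm{poly}(n/\epsilon)$ time and random examples, and its error is $(1+\alpha)\mathrm{opt}+\epsilon$. Under nasty noise its error is $(2+\alpha)\mathrm{opt}+\epsilon$. The marginal can be any unknown distribution of polynomially bounded density relative to the uniform or the Gaussian distribution. Earlier polynomial-time algorithms achieved $\mathrm{opt}^{\Omega(1)}$ for one halfspace on the hypercube and $\mathrm{opt}^{1-c}$ for one PTF under the Gaussian.

The proof splits any dense measure on the hypercube into polynomially many pieces, on most of which the target has a sandwiching polynomial of constant degree. It requires no anti-concentration of the marginal.

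## 1 Introduction

A degree-$d$ PTF is a function $\mathrm{sign}(p(x))$, where $p$ is a real polynomial of degree at most $d$ in $n$ variables. Let $\mathcal C_{d,m}$ be the class of functions $F(\mathrm{sign}\,p_1,\dots,\mathrm{sign}\,p_m)$ with $F$ an arbitrary Boolean function and $\deg p_l\le d$. These are the semialgebraic sets of bounded complexity. They include intersections and parities of PTFs, and classifiers computed by networks with a bounded number of piecewise polynomial units. We study how to learn them from corrupted data.

**Definition 1.1 (Marginals and Noise Models).** Let $\gamma$ be the uniform distribution on $\{\pm1\}^n$. A distribution $\mathcal D_x$ is *$L$-smooth* if $\mathcal D_x\le L\gamma$.

- In the *agnostic* model, examples are drawn from a distribution $\mathcal D$ with marginal $\mathcal D_x$ and arbitrary labels. The error of $h$ is $\Pr_{\mathcal D}[h(x)\ne y]$, and $\mathrm{opt}$ is the least error in $\mathcal C_{d,m}$.
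- In the *nasty noise* model [BEK02], points from $\mathcal D_x$ are labeled by some $f\in\mathcal C_{d,m}$. An adversary who sees the whole sample then replaces an $\mathrm{opt}$ fraction of it. The error of $h$ is $\Pr_{\mathcal D_x}[h\ne f]$.

**Theorem 1.2 (Main Learning Result).** *Fix $d,m\ge1$ and $\alpha>0$. There is an algorithm that, given $\epsilon$ and $L$, uses $(nL/\epsilon)^{O_{d,m,\alpha}(1)}$ time and examples. For every $L$-smooth marginal, with probability at least $0.9$ its output has error at most*

1. *$(1+\alpha)\,\mathrm{opt}+\epsilon$ in the agnostic model, and*
2. *$(2+\alpha)\,\mathrm{opt}+\epsilon$ in the nasty noise model.*

*The same holds, with a randomized hypothesis, for marginals $\mathcal D_x\le L\cdot\mathcal N(0,I)$ on $\mathbb R^n$.*

**Discussion.** Diakonikolas, Kane, Kontonis, Liu and Zarifis [DKKLZ24] learn one PTF under the Gaussian with error $O_{c,d}(\mathrm{opt}^{1-c})+\epsilon$, and they ask whether $O_d(\mathrm{opt})$ is possible. Their method depends on Gaussian anti-concentration. On the hypercube a polynomial can be exponentially smaller than its norm on most of the domain, and far less has been established. This suggests a broader question:

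> *Does polynomial time suffice to come arbitrarily close to the optimal error, in ratio, for all semialgebraic concepts and without anti-concentration?*

Theorem 1.2 answers this in the agnostic model, and its Gaussian case answers the question of [DKKLZ24]. We know of no earlier $\mathrm{poly}(n/\epsilon)$ algorithm that learns an intersection of two quadratic PTFs on the hypercube from random examples, even without noise.

One cannot take $\alpha=0$, even for Gaussian halfspaces, under standard lattice assumptions [DKR23, Tie23]. Our hypothesis is improper, and we do not estimate the exponent in the running time. We do not claim that the factor $2$ for nasty noise is optimal.

### 1.1 Prior Work

Polynomial regression gives agnostic error $\mathrm{opt}+\epsilon$ in time $n^{\mathrm{poly}(1/\epsilon)}$ [KOS04, KKMS08]. Recent work reaches this error under contamination as well, with a degree that again grows with $1/\epsilon$ [KSTV26].

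For continuous marginals, localization gives $O(\mathrm{opt})$ for halfspaces in polynomial time [ABL17, DKS18]. Daniely [Dan15] gave an approximation scheme for homogeneous halfspaces on the sphere. Diakonikolas, Iakovidis, Kane and Ma [DIKM26] use a partition of Gaussian space to obtain ratio $1+\alpha$ for concepts that depend on few directions, including low-dimensional PTFs. Functions of halfspaces under log-concave marginals are treated in [DKM26]. A general PTF depends on all $n$ directions, and the best bound we know for it is that of [DKKLZ24].

On the hypercube, Diakonikolas and Kane [DK19] obtain a dimension-free error bound for one PTF, which decays very slowly with $\mathrm{opt}$. Chandrasekaran, Klivans, Stavropoulos and Vasilyan [CKSV25] obtain $O(\mathrm{opt}^{1/25})+\epsilon$ for one halfspace in fully polynomial time.

### 1.2 Organization

Section 2 outlines the proof and Section 3 collects standard facts. Section 4 constructs random cubes inside a dense measure. Sections 5 and 6 prove the two structural results, and Section 7 combines them into a distinguisher. Section 8 gives the learner.

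## 2 Technical Overview

**Learning via Distinguishing.** An argument in the style of the hard-core and dense model theorems [Imp95, TTV09] reduces learning to the following task. We have an explicit measure $\gamma_w\le\mathrm{poly}(L/\epsilon)\,\gamma$ and a data measure $\rho$. Some unknown semialgebraic set $A$ satisfies $\gamma_w(A)\ge\rho(A)+\alpha$. We must find any set on which $\gamma_w$ noticeably exceeds $\rho$.

If some polynomial $q\le1_A$ of constant degree had $\gamma_w(q)\approx\gamma_w(A)$, comparing moments would suffice, as in testable learning [GKK23]. Such a $q$ need not exist. We show that it does exist on most pieces of a decomposition of $\gamma_w$ that can be computed without knowing $A$.

**Cubes in a Dense Measure.** Our basic object is a random cube of constant dimension whose vertices are all distributed essentially as $\gamma_w$. A low-degree polynomial remains low-degree on such a cube, so Fourier analysis applies there even if $\gamma_w$ has no structure. The construction adapts the cubic measures of Host and Kra [HK05].

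### 2.1 Removing Scales with an Anchor

Suppose that $|p|\approx1$ on half of a piece and $|p|\approx2^{-n}$ on the other half. The low moments of $p$ then say nothing useful about its sign on the second half.

We condition on a second vertex of the cube, the *anchor*. It lies at relative distance about $1/2$ from the point $x$, so the conditional measure is still dense. Yet the anchor determines all the significant scales of $p$ on the cube. This lets us write down a *positive* polynomial $\psi$ of bounded degree such that $\psi p$ has a single scale. Multiplying by $\psi$ does not change the PTF.

We then build sandwiching polynomials by approximating resolvents $1/(P-\mathrm i)$. This is a quantitative use of a classical criterion for determinacy in the moment problem [Sim98].

### 2.2 Hypercontractivity via Pinning

The sandwich is accurate on all but a tiny fraction of the cubes, but it may be huge on the rest. We therefore split once more, into pieces on which all low-degree polynomials are hypercontractive.

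A piece has this property once the average of every low-degree polynomial over a random cube is concentrated, and that condition is an eigenvalue computation. While it fails, we reveal a noisy copy of an offending average. An entropy inequality shows that only $O(\log(nL/\epsilon))$ information is revealed in total, so the pieces remain dense. Pinning of this kind appears in [RT12, Eld20]. Our accounting is in the spirit of Petridis's extremal argument [Pet12].

## 3 Preliminaries

**Notation.** We write $\mu(F)=\int F\,d\mu$ and identify sets with their indicators. For $w:\{\pm1\}^n\to[0,1]$, let $\gamma_w$ be the probability measure proportional to $w\gamma$. A *coin* for $w$ is a randomized procedure that accepts $x$ with probability $w(x)$. It lets us sample from $\gamma_w$ by rejection.

Constants and the degrees of $\mathrm{poly}(\cdot)$ may depend on all parameters declared fixed. We count arithmetic operations. Sampling estimates are made accurate with probability as close to $1$ as needed, at logarithmic cost. In the analysis, a run is regarded as aborted at its first inaccurate estimate.

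**Polynomials on the Cube.** Norms are taken under the uniform measure, and $T_\rho$ is the noise operator. Put $L_iP(\omega)=(P(\omega)-P(\omega^{\oplus i}))/2$ and $\mathrm{Inf}_i(P)=\|L_iP\|_2^2$. If $\deg P\le d$, then $\sum_i\mathrm{Inf}_i(P)\le d\|P\|_2^2$. For a partial assignment $a$, we view the restriction $P_a$ as a function of all the variables.

Let $N_J[P](\sigma)$ be the $L_2$ norm of $P$ on the subcube that agrees with $\sigma$ on $J$. For $J\subseteq J'$, Markov's inequality gives
$$\Pr\big[N_{J'}[P]>N_J[P]/\sqrt\eta\,\big]\le\eta. \tag{1}$$
When $J'$ contains every variable, $N_{J'}[P]=|P|$.

**Fact 3.1 (Hypercontractivity [OD14]).** *For complex-valued $P$ and $q\ge2$, we have $\|T_\rho P\|_q\le\|P\|_2$ whenever $\rho^2\le1/(q-1)$. Hence $\|P\|_q\le(q-1)^{\deg P/2}\|P\|_2$.*

**Fact 3.2 ([MOO10, CW01]).** *For all $d,\eta$ there is $\tau>0$ such that the following holds. If $P\not\equiv0$ is real, has degree at most $d$, and has all influences at most $\tau\|P\|_2^2$, then $\Pr[|P|\le\tau\|P\|_2]\le\eta$.*

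If $\mathrm{Var}\,P\le\sqrt\tau\|P\|_2^2$, this is Chebyshev's inequality. Otherwise it follows from the invariance principle and the Carbery–Wright inequality.

**Fact 3.3 ([Mur71]).** *Every degree-$d$ PTF on $\{\pm1\}^n$ equals $\mathrm{sign}(p)$ for some $p$ of degree at most $d$ with $1\le|p|\le2^{n^{O(d)}}$.*

The next lemma is a form of the regularity lemma of [DSTW10, Kan12].

**Lemma 3.4.** *For all $d,\eta$ there are $t$ and $c_0>0$ such that every nowhere-zero real $P$ of degree at most $d$ has a set $J$ of at most $t$ variables with $\Pr[|P|<c_0N_J[P]]\le\eta$.*

*Proof.* Take $\tau$ from Fact 3.2 for $\eta/3$, and call a polynomial *regular* if it meets the hypothesis of that fact. Suppose $H$ contains every variable of influence above $\tau_1\|P\|_2^2$, and let $a$ be a random assignment to $H$. Jensen's inequality and Fact 3.1 give
$$\mathbb E\sum_i\mathrm{Inf}_i(P_a)^2\le\sum_{i\notin H}\|L_iP\|_4^4\le9^dd\,\tau_1\|P\|_2^4,\qquad \mathbb E\|P_a\|_2^4\le9^d\|P\|_2^4 .$$
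By the Paley–Zygmund inequality, $\|P_a\|_2^2\ge\|P\|_2^2/2$ with probability at least $9^{-d}/4$. So for small $\tau_1$, Markov's inequality shows that $P_a$ is regular with probability at least $9^{-d}/8$.

Let $J_0=\emptyset$. Form $J_{l+1}$ by adding to $J_l$ each variable with influence above $\tau_1\|P_a\|_2^2$ in $P_a$ for some assignment $a$ to $J_l$. Then $|J_{l+1}|\le|J_l|+2^{|J_l|}d/\tau_1$.

Reveal a random point on $J_1,J_2,\dots$ in turn. Within a bounded number $s$ of rounds, some restriction is regular, except with probability $\eta/3$. Condition on the first such restriction, say in round $l$. Then $|P|\ge\tau N_{J_l}[P]$ and $N_{J_s}[P]\le\sqrt{3/\eta}\,N_{J_l}[P]$, each except with probability $\eta/3$. Take $J=J_s$. ∎

## 4 Cubes in a Dense Measure

An *$r$-cube* is a pair $c=(z,\ell)$ with $z\in\{\pm1\}^n$ and *labels* $\ell:[n]\to\{0,\dots,r\}$. Its vertices are the points
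$$c(\omega)_i=z_i\,\omega_{\ell(i)},\qquad\omega\in\{\pm1\}^r,\quad\omega_0=1.$$
Note that $\deg(p\circ c)\le\deg p$. Let $\pi_0$ be the uniform distribution on $r$-cubes.

**Lemma 4.1 (Doubling).** *Fix $r$ and $\beta\in(0,1)$. Given a coin for $w$ and a bound $\mu\le\gamma(w)$, we can implement in time $\mathrm{poly}(n/\mu)$ a coin for a function $u$ on $r$-cubes with $\pi_0(u)\ge(\mu/2)^{O(1)}$. Under the distribution $\pi\propto u\pi_0$, every vertex $c(\omega)$ has law at most $(1+\beta)\gamma_w$.*

*Proof.* Let $\pi_0^j$ be obtained from $\pi_0$ by changing all labels above $j$ to $0$. We construct $u_j$ on $j$-cubes, together with bounds $\mu_j\le\pi_0^j(u_j)$, starting from $u_0=w$.

Draw $c=(z,\ell)\sim\pi_0^j$. Put each coordinate with label $0$ into a set $B$ independently with probability $2/(r+1-j)$. Resample $z_B$ to get $c'=(z',\ell)$. Giving label $j+1$ to the coordinates where $z$ and $z'$ differ yields a cube $c^+\sim\pi_0^{j+1}$. Its two faces in the new direction are $c$ and $c'$.

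These faces are i.i.d. given $e=(\ell,B,z_{[n]\setminus B})$. Put $s=\mathbb E[u_j(c)\mid e]$ and $M=\lceil1/(\beta'\mu_j)\rceil$, and define
$$\tilde u=u_j(c)\,u_j(c')\,\frac1M\sum_{l=0}^{M-1}(1-s)^l,\qquad u_{j+1}(c^+)=\mathbb E[\tilde u\mid c^+].$$
To flip a coin for $u_{j+1}$, sample $B$ given $c^+$ and choose $l$ at random. Accept if the coin for $u_j$ accepts $c$ and $c'$ and rejects $l$ fresh completions of $e$.

We have
$$\mathbb E[\tilde u\mid e,c]=u_j(c)\,\frac{1-(1-s)^M}{M}\le \frac{u_j(c)}M .$$
Since $s(1-s)^M\le1/M$, we also have $\mathbb E\tilde u\ge(1-\beta')\pi_0^j(u_j)/M$. So we may take $\mu_{j+1}=(1-\beta')\mu_j/M$. After normalization, the law of each face is at most $(1-\beta')^{-1}$ times the previous normalized law. Choose $\beta'$ with $(1-\beta')^{-r}\le1+\beta$. ∎

**Lemma 4.2 (Entropy Inequality).** *Let $\pi$ be any distribution on $r$-cubes, and let $\nu$ be the law of a uniformly random vertex of $c\sim\pi$. Then*
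$$K_r\,\mathrm{KL}(\nu\|\gamma)\le\mathrm{KL}(\pi\|\pi_0),\qquad K_r=\tfrac12\big(\ln(2r+2)-1\big).$$

*Proof.* We prove the bound with $\mathbb E_\omega\mathrm{KL}(c(\omega)\|\gamma)$ in place of $\mathrm{KL}(\nu\|\gamma)$. This is stronger, by convexity.

First let $n=1$. There are $M=2r+2$ cubes $(\pm,j)$, with probabilities $t_{\pm,j}/M$. The bit $c(\omega)$ has mean $\sum_jb_j\omega_j$, where $b_j=(t_{+,j}-t_{-,j})/M$. The divergence of a bit from uniform is at most its squared mean, so
$$\mathbb E_\omega\mathrm{KL}(c(\omega)\|\gamma)\le\sum_jb_j^2\le2M^{-2}\sum(t_{\pm,j}-1)^2.$$
The ratio $(t\ln t-t+1)/(t-1)^2=\int_0^1\frac{1-v}{1+v(t-1)}dv$ decreases in $t$. On $[0,M]$ it is therefore at least $(\ln M-1)/M$. Hence $\mathrm{KL}(\pi\|\pi_0)\ge(\ln M-1)M^{-2}\sum(t_{\pm,j}-1)^2$, as required.

For general $n$, use the chain rule and apply this bound to $(z_i,\ell(i))$ given the earlier pairs. Those pairs determine $c(\omega)_{<i}$. By convexity, conditioning only on $c(\omega)_{<i}$ can only decrease the expected divergence of $c(\omega)_i$. Summing over $i$ completes the proof. ∎

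## 5 Sandwiching Polynomials from an Anchor

Fix a $(2k-1)$-cube $c$. In this section $\omega_0$ is a variable like the others, so $c$ is defined on $\{\pm1\}^{2k}$. The *anchor experiment* has three steps.

1. Split the $2k$ labels at random into pairs numbered $1,\dots,k$. Let $g(i)$ be the number of the pair containing $\ell(i)$.
2. Draw $\xi'\in\{\pm1\}^{2k}$ uniformly.
3. Obtain $\xi$ from $\xi'$ by flipping one random member of each pair.

Put $x=c(\xi)$, $x'=c(\xi')$ and $\theta=(g,x')$. We call $x'$ the anchor.

For $\sigma\in\{\pm1\}^k$, let $\xi^\sigma$ be $\xi$ with both members of pair $j$ multiplied by $\sigma_j$. Correspondingly, $x^\sigma_i=x_i\sigma_{g(i)}$. The *orbit average* of $F$ is $\langle F\rangle(x)=\mathbb E_\sigma F(x^\sigma)$. Steps 1 and 2 determine $\theta$ and the orbit of $x$, and Step 3 selects a uniform point of that orbit.

**Theorem 5.1 (Anchored Sandwiching).** *For all $d,m,\alpha_0$ there is $D$ such that, for every $\delta>0$, the following holds for some $k$. Each set $A\in\mathcal C_{d,m}$ has a family of polynomials $q_\theta$ of degree at most $D$, with $-2^{\mathrm{poly}(n)}\le q_\theta\le1_A$ everywhere, such that for every cube $c$,*
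$$\Pr\big[\langle1_A-q_\theta\rangle(x)>\alpha_0\big]\le\delta.$$

It is essential that $D$ does not depend on $\delta$. We first show that the anchor sees the same scales as $x$. We then remove these scales and approximate resolvents.

### 5.1 The Anchor Determines the Scales

The proof below uses a second moment calculation for random identifications of variables, of the kind used for dimension reduction in [GKR18].

**Lemma 5.2.** *Fix $d,t,\delta$ and let $k$ be large enough. Let $P$ be a nowhere-zero real polynomial of degree at most $d$ on $\{\pm1\}^{2k}$. With probability at least $1-\delta$ over Steps 1 and 2, some outcome $\xi^\circ$ of Step 3 has the following property. The polynomials $X(\sigma)=P((\xi^\circ)^\sigma)$ and $X'(\sigma)=P((\xi')^\sigma)$ satisfy*
$$\tfrac12N_J[X']\le N_J[X]\le2N_J[X']\quad\text{everywhere, for all }J\subseteq[k]\text{ with }|J|\le t.$$

*Proof.* Choose $\tau$ with $\tau+2\sqrt{2^{t+3}t\tau}\le1/3$. Let $V_0=\emptyset$. Form $V_{l+1}$ by adding to $V_l$ each $i$ such that $\mathrm{Inf}_i(P_a)>\tau\|P_a\|_2^2$ for some assignment $a$ to a subset of $V_l$. The size of $V=V_{2t+1}$ is bounded independently of $k$.

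Let $F$ have degree at most $2d$. Then $\mathbb E_\sigma F((\xi')^\sigma)=\sum_S\hat F(S)\prod_{i\in S}\xi'_i$, where $S$ ranges over unions of pairs. A fixed nonempty $S$ with $|S|\le2d$ is such a union with probability at most $2d/k$. By orthogonality over $\xi'$,
$$\mathbb E\big(\mathbb E_\sigma F((\xi')^\sigma)-\mathbb EF\big)^2\le(2d/k)\|F\|_2^2 .$$
The same holds for the orbit of $\xi$.

Apply this to $P_a^2$ and to every $(L_iP_a)^2$. By Fact 3.1, their squared norms sum to at most $9^d(1+d^2)\|P_a\|_2^4$. Hence, with probability $1-O(1/k)$, both of the following hold.

- No pair is contained in $V$.
- For every partial assignment $a$ to $V$, the averages of $P_a^2$ and of every $(L_iP_a)^2$ over both orbits are within $\tau\|P_a\|_2^2$ of their means.

Assume this, and let $\xi^\circ$ flip a member outside $V$ in each pair.

Fix $J$ and $\sigma$, and let $\bar J$ be the union of the pairs in $J$. Since $|\bar J|\le2t$, it misses $V_{l+1}\setminus V_l$ for some $l\le2t$. The points $(\xi^\circ)^\sigma$ and $(\xi')^\sigma$ give the same assignment $a$ to $\bar J\cap V_l$. Normalize so that $\|P_a\|_2=1$. Every variable in $\bar J$ then has influence at most $\tau$ in $P_a$.

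Let $Z(\sigma')=P_a((\xi')^{\sigma'})$, so that $|\|Z\|_2-1|\le\tau$. For a pair $j=\{i,i'\}\in J$, the function $L_jZ$ is the restriction to the orbit of $L_iP_a(\omega)+L_{i'}P_a(\omega^{\oplus i})$. Since $(L_{i'}P_a)^2$ does not depend on $\omega_{i'}$, each term has mean square at most $2\tau$ on the orbit. Thus $\mathrm{Inf}_j(Z)\le8\tau$.

It follows that $Z$ is within $\sqrt{8t\tau}$ in $L_2$ of a function that does not depend on the variables in $J$. On each subcube fixing $J$, the distance is at most $\sqrt{2^{t+3}t\tau}$. Therefore $N_J[X'](\sigma)=N_J[Z](\sigma)\in[2/3,4/3]$. The same argument applies to $X$. ∎

### 5.2 Rescaling by a Positive Polynomial

**Lemma 5.3.** *For all $d,\eta$ there are $d_1,C$ such that the following holds for every $\delta>0$ and all large $k$. Let $p$ be as in Fact 3.3. There are polynomials $\tilde p_\theta$ of degree at most $d_1$, bounded by $2^{\mathrm{poly}(n)}$ and with the same sign as $p$ everywhere. For every cube $c$, with probability at least $1-\delta$,*
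$$\langle\tilde p_\theta^2\rangle(x)\le C^2\qquad\text{and}\qquad\big\langle1[|\tilde p_\theta|<1/C]\big\rangle(x)\le\eta .$$

*Proof.* Take $t,c_0$ from Lemma 3.4 for $\eta/4$. The polynomial $X'(\sigma)=p((x')^\sigma)$ is determined by $\theta$. Let $J$ be the set that Lemma 3.4 gives for it, and let $\Sigma$ be the group of all $\sigma$ that equal $1$ outside $J$.

Define the polynomial $e(x)=\mathbb E[p(x^\sigma)^2\mid\sigma_J=\mathbf 1]$, which is at least $1$. Let $\mathcal S=\{e((x')^\sigma)^{1/2}:\sigma\in\Sigma\}$ be the set of scales seen by the anchor. Put $\tilde p_\theta=\psi p$, where
$$\psi(x)=\sum_{s\in\mathcal S}s\cdot\frac{\prod_{\sigma\in\Sigma\setminus\{\mathbf 1\}}\big(e(x^\sigma)+s^2\big)}{\prod_{\sigma\in\Sigma}\big(e((x')^\sigma)+s^2\big)} .$$
The denominators depend only on $\theta$ and are at least $1$. So $\psi$ is a positive polynomial of degree at most $2^{t+1}d$, bounded by $2^{\mathrm{poly}(n)}$.

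Apply Lemma 5.2 to $p\circ c$ with size bound $2t$, and assume that its conclusion holds. On the orbit of $x$, the function $\sqrt e$ is $N_J[X]$. The full product $\prod_{\sigma\in\Sigma}(e(x^\sigma)+s^2)$ is constant on this orbit, and it is within a factor $4^{2^t}$ of the corresponding denominator. So $\psi$ is within this factor of $\sum_ss/(e+s^2)$.

Each term of that sum is at most $1/(2\sqrt e)$. Some $s$ is within a factor $2$ of $\sqrt e$, and its term is at least $2/(5\sqrt e)$. Thus $\psi\sqrt e\in[1/C_1,C_1]$ on the orbit, where $C_1$ depends only on $t$. Since $\langle p^2/e\rangle=1$, the first claim follows.

For the second claim, let $J''$ be the set that Lemma 3.4 gives for $X$, and put $J'=J\cup J''$. By that lemma and (1), each of the four inequalities
$$|X|\ge c_0N_{J''}[X],\quad N_{J''}[X]\ge\tfrac{\sqrt\eta}2N_{J'}[X],\quad N_{J'}[X']\ge\tfrac{\sqrt\eta}2|X'|,\quad|X'|\ge c_0N_J[X']$$
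fails on at most an $\eta/4$ fraction of $\sigma$. Moreover, $N_{J'}[X]\ge N_{J'}[X']/2$ and $N_J[X']\ge N_J[X]/2$ everywhere. Chaining these gives $|p|\ge(c_0^2\eta/16)\sqrt e$ on all but an $\eta$ fraction of the orbit. ∎

### 5.3 Approximating Resolvents

**Lemma 5.4.** *For all $d_1,B,\eta$ there is $d_2$, independent of $k$, with the following property. For every $g$ and every real polynomial $P$ of degree at most $d_1$ on $\{\pm1\}^n$, there is a complex polynomial $Q$ of degree at most $d_2$ such that*
$$\langle P^2\rangle(x)\le B^2\quad\Longrightarrow\quad\big\langle|(P-\mathrm i)Q-1|^2\big\rangle(x)\le\eta^2 .$$
*Moreover, $|Q|\le(k+1+\max|P|)^{O(1)}$.*

*Proof.* First consider one orbit, on which $P$ is a polynomial in $\sigma$ with $\|P\|_2\le B$. The function $\phi=1/(P-\mathrm i)$ is bounded by $1$ and has total influence at most $d_1B^2$. Therefore
$$\|\phi-T_\rho\phi\|_4^4\le4\|\phi-T_\rho\phi\|_2^2\le4(1-\rho)d_1B^2 .$$
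Let $R$ be the part of $T_\rho\phi$ of degree at most $D_0$. Put $q=1+1/\rho$ and define $q'$ by $1/q+1/q'=1/2$. Fact 3.1 gives $\|T_\rho\phi-R\|_q\le\rho^{D_0/2}$, so
$$\|(P-\mathrm i)R-1\|_2\le\|P-\mathrm i\|_4\,\|\phi-T_\rho\phi\|_4+\|P-\mathrm i\|_{q'}\,\rho^{D_0/2}.$$
By Fact 3.1 again, this is at most $\eta/2$ if we take $\rho$ close to $1$ and then $D_0$ large. Both choices depend only on $d_1,B,\eta$.

It remains to find one polynomial in $x$ that works on all such orbits. Let $M$ be multiplication by $P-\mathrm i$, acting on polynomials in $\sigma$ of degree at most $D_0$. Its singular values lie between $1$ and $\Lambda=3^{(d_1+D_0)/2}(B+1)$. Let $\Pi$ be the projection onto degree at most $D_0$, and iterate from $Q_0=0$:
$$Q_{j+1}=Q_j-\Lambda^{-2}\,\Pi\big[(P+\mathrm i)\big((P-\mathrm i)Q_j-1\big)\big].$$
This is gradient descent for $\|MQ-1\|_2^2$. The minimizer $Q^*$ has norm at most $1$, so $\|M(Q_j-Q^*)\|_2\le\Lambda(1-\Lambda^{-2})^j$. After a bounded number of steps the residual is at most $\eta$.

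Finally, $\Pi$ extends to all functions on $\{\pm1\}^n$ by
$$\Pi F(x)=\mathbb E_\sigma\Big[F(x^\sigma)\sum_{|S|\le D_0}\prod_{j\in S}\sigma_j\Big].$$
This operator does not increase the degree in $x$, and it multiplies sup norms by at most $(k+1)^{D_0}$. So the iteration defines polynomials in $x$ of degree at most $2jd_1$, with the stated bound. ∎

**Lemma 5.5.** *Let $\varphi:\mathbb R^m\to\mathbb R$ be bounded and continuous, and let $\eta>0$. There are finitely many $a_j\in\mathbb C$ and $v_j\in\mathbb R^m$ such that, for all $t\in\mathbb R^m$,*
$$\Big|\varphi(t)-\sum_j\frac{a_j}{v_j\cdot t-\mathrm i}\Big|\le\eta\,(1+|t|^2).$$

*Proof.* Divide by $1+|t|^2$ and work in $C_0(\mathbb R^m)$. If the claim failed, the Hahn–Banach and Riesz theorems would give a nonzero finite complex measure that annihilates every $1/(v\cdot t-\mathrm i)$.

Project this measure onto any line. By rescaling $v$, the Cauchy transform of the projection vanishes on the imaginary axis away from $0$. By analyticity it vanishes off the real axis, so the projection is zero by Stieltjes inversion. The Fourier transform of the measure then vanishes identically, a contradiction. ∎

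### 5.4 Proof of Theorem 5.1

Write $1_A=F(\mathrm{sign}\,p_1,\dots,\mathrm{sign}\,p_m)$, with each $p_l$ as in Fact 3.3. Apply Lemma 5.3 to each $p_l$, with $\eta=\alpha_0/(3m)$ and failure probability $\delta/m$. This gives a vector of polynomials $\tilde p$ depending on $\theta$.

Define the continuous function $\varphi(t)=F(\mathrm{sign}\,t)\min(1,C\min_l|t_l|)$. Then $\varphi(\tilde p)\le1_A$ everywhere.

Apply Lemma 5.5 to $\varphi$ with $\eta_1=\alpha_0/(6+6mC^2)$. Then apply Lemma 5.4 to each $v_j\cdot\tilde p$, with $B=C\|v_j\|_1$ and $\eta_2=\alpha_0/(12\sum_j|a_j|+1)$. Call the resulting polynomials $Q_j$, and put $E_j=(v_j\cdot\tilde p-\mathrm i)Q_j-1$. Everywhere,
$$\big|Q_j-1/(v_j\cdot\tilde p-\mathrm i)\big|\le|E_j|\le\eta_2+|E_j|^2/\eta_2 .$$
Hence the real polynomial
$$q_\theta=\mathrm{Re}\sum_ja_jQ_j-\sum_j|a_j|\big(\eta_2+|E_j|^2/\eta_2\big)-\eta_1\big(1+|\tilde p|^2\big)$$
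satisfies $q_\theta\le\varphi(\tilde p)\le1_A$ and is bounded by $2^{\mathrm{poly}(n)}$. There are finitely many $F$, so its degree is bounded in terms of $d,m,\alpha_0$ alone.

With probability at least $1-\delta$, the conclusion of Lemma 5.3 holds for every $l$. In that case $\langle1_A-\varphi(\tilde p)\rangle\le\alpha_0/3$, and
$$\langle\varphi(\tilde p)-q_\theta\rangle\le4\eta_2\sum_j|a_j|+2\eta_1(1+mC^2)\le2\alpha_0/3 .$$
This proves the theorem. ∎

## 6 Efficient Decomposition into Hypercontractive Pieces

**Theorem 6.1 (Hypercontractive Pieces).** *Fix $D$ and $\beta\in(0,1)$. There is an algorithm that takes a coin for $w$, a bound $\mu\le\gamma(w)$ and a number $W\ge2$, and runs in time $\mathrm{poly}(n,1/\mu,\log W)$. It aborts with probability at most $\beta$, and in that case we set $\nu=0$. Otherwise it determines a distribution $\nu$ and outputs a linear form $\hat\nu$ and a positive definite quadratic form $\hat{\mathsf A}$. These satisfy the following, for all $q$ of degree at most $D$.*

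1. *$\mathbb E\nu\le(1+\beta)\gamma_w$, and $\nu\le\mathrm{poly}(n,1/\mu,\log W)\,\gamma$.*
2. *$\nu(q^2)\le2\hat{\mathsf A}(q)$ and $|\hat\nu(q)-\nu(q)|\le\beta\hat{\mathsf A}(q)^{1/2}$.*
3. *If $|q|\le W$, then $\hat{\mathsf A}(q)\le2\nu(q^2)+2$ and $\nu(q^2)^{1/2}\le\max\{1,3^{D+1}\nu(|q|)\}$.*

The algorithm draws a secret cube and gradually reveals information about it. The piece $\nu$ is the posterior law of a random vertex of that cube. A second kind of step removes outliers, as in [DV04], so that all estimates have good relative accuracy.

### 6.1 The Algorithm

Put $\beta'=\beta/5$, $\lambda=9^{-D}/6$ and $\zeta=W^{-4}$. Choose $r$ with $K_r\ge5/\lambda$. Let $\pi$ be given by Lemma 4.1, so that $\pi\le L_0\pi_0$ with $L_0=\mathrm{poly}(2/\mu)$. We work in the space of polynomials of degree at most $2D$, of dimension $N$. Write $\bar F(c)$ for the average of $F$ over the vertices of $c$.

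The state has two parts:

- a weight function $u$ on cubes, initially $1$;
- a list $\mathcal Q$ of polynomials, initially the monomials.

Let $\pi_u\propto u\pi$, and let $\nu$ be the law of its random vertex. Every member of $\mathcal Q$ will be bounded by $1$ on all cubes in the support of $u$.

Identify polynomials with their coefficient vectors. Put $\mathsf M=\sum_{G\in\mathcal Q}GG^\top$ and $\|F\|_{\mathcal Q}^2=F^\top\mathsf M^{-1}F$. Then $F$ is a combination of $\mathcal Q$ whose coefficients have Euclidean norm $\|F\|_{\mathcal Q}$. So $|F|\le|\mathcal Q|^{1/2}\|F\|_{\mathcal Q}$ on the support. Define the quadratic forms
$$\mathsf A(F)=\nu(F^2)+\zeta\gamma(F^2),\qquad\mathsf B(F)=\mathrm{Var}_{\pi_u}\bar F .$$

Let $S$ be a large constant times $N\log(N/\zeta)$. Put
$$\tau=\frac{\beta'}{3\cdot2^rS},\qquad v_0=\frac{\lambda\tau}{16(N+S)}.$$
Choose $T=\mathrm{poly}(n,1/\mu,\log W)$ with $(T-S)v_0\beta'\ge\Lambda$, where $\Lambda=\ln(L_0(T+1))$. Put $U=e^{1+3\Lambda/\beta'}$ and $\tau'=\min\{\lambda\tau/10,\ \beta\tau,\ 1/T\}$.

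**Algorithm 1 (Piece Sampler).** Draw $c^*\sim\pi$. Repeat the following, and abort if it has not stopped after $T$ rounds.

1. Estimate $Z=\pi(u)$ within $\beta'/(2T)$, and abort if the estimate is below $\beta'/T$. From fresh samples of $\pi_u$, compute forms $\hat\nu,\hat{\mathsf A},\hat{\mathsf B}$ that are within $\tau'$ of $\nu,\mathsf A,\mathsf B$ on all $F$ with $\|F\|_{\mathcal Q}=1$.
2. *Shrink.* If some such $F$ has $\hat{\mathsf A}(F)\le2\tau$, add $F$ to $\mathcal Q$. Set $u=0$ on all cubes having a vertex with $|F|>1$. Abort if $u(c^*)=0$.
3. *Tilt.* Otherwise, if some such $F$ has $\hat{\mathsf B}(F)\ge2\lambda\hat{\mathsf A}(F)$, put $G=(F-\hat\nu(F))/(4\sqrt{N+S})$. Draw $b\in\{\pm1\}$ with mean $\bar G(c^*)$, and multiply $u$ by $1+b\bar G$. Set $u=0$ wherever it now exceeds $U$. Abort if $u(c^*)=0$.
4. Otherwise, stop and output $\hat\nu,\hat{\mathsf A}$.

### 6.2 Proof of Theorem 6.1

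**Running Time.** A shrink step doubles $\det\mathsf M$ and adds a polynomial with $\gamma(F^2)\le1/\zeta$. After $s$ such steps, $2^s\le(1+s/\zeta)^N$, so $s\le S$. In particular, $|G|\le1/2$ on the support in a tilt step.

We always have $u\le U$, and $Z\ge\beta'/(2T)$ whenever we sample. So rejection sampling is efficient, and $\nu\le(2TUL_0/\beta')\gamma$. Steps 2 and 3 are eigenvalue computations.

**Information Bound.** Let $\Theta$ be the transcript. It consists of the fresh samples, the bits $b$, and the flags saying whether $u(c^*)=0$. Until an abort, the posterior law of $c^*$ is exactly $\pi_u$. Let $x^*$ be a random vertex of $c^*$. The average of its posteriors is its prior, which proves item 1.

Consider a tilt step, and put $v=\mathrm{Var}_{\pi_u}\bar G$. The accuracy of the estimates gives $\mathsf B(F)\ge\lambda\mathsf A(F)\ge\lambda\tau$. So $v\ge v_0$ and $v\ge\lambda\mathrm{Var}_\nu G$.

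Condition on the past. Bounding divergence by $\chi^2$ gives $I(c^*;b)\le4v/3$. Also $\mathrm{Cov}(b,G(x^*))=v$. By Pinsker's inequality and Cauchy–Schwarz,
$$I(x^*;b)\ge\tfrac12\mathrm{Var}\,\mathbb E[b\mid x^*]\ge\frac{v^2}{2\,\mathrm{Var}_\nu G}\ge\frac{\lambda v}2 .$$

Given the past, the fresh samples are independent of $(c^*,x^*)$. The whole sequence of flags has entropy at most $\ln(T+1)$. Let $V$ be the sum of $v$ over all tilt steps. The chain rule gives
$$I(c^*;\Theta)\le\tfrac43\mathbb EV+\ln(T+1),\qquad I(x^*;\Theta)\ge\tfrac\lambda2\mathbb EV .$$
On the other hand, apply Lemma 4.2 to the final posterior $\pi_\Theta$, with vertex law $\nu_\Theta$:
$$K_r\,I(x^*;\Theta)\le K_r\,\mathbb E\,\mathrm{KL}(\nu_\Theta\|\gamma)\le\mathbb E\,\mathrm{KL}(\pi_\Theta\|\pi_0)\le I(c^*;\Theta)+\ln L_0 .$$
Since $K_r\lambda/2\ge5/2$, we conclude that $\mathbb EV\le\Lambda$ and $I(c^*;\Theta)\le3\Lambda$.

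**Probability of Aborting.** There are four ways to abort.

- *Timeout.* This requires $V\ge(T-S)v_0$, which has probability at most $\beta'$.
- *Step 1.* The probability of a surviving transcript is $Z$ times its probability when the bits $b$ are fair and the flags are ignored. So in each round, $Z<1.5\beta'/T$ occurs with probability at most $1.5\beta'/T$.
- *Step 2.* Each shrink step aborts with probability at most $2^r\nu(F^2)\le3\cdot2^r\tau$. The total is at most $\beta'$.
- *Step 3.* Since $|\nu(G)|\le1/T$, a tilt multiplies $Z$ by at most $1+1/T$, so $Z\le e$ throughout. After an abort in Step 3, the posterior has density at least $U/e$ relative to $\pi$ on its support. Then $\mathrm{KL}(\pi_\Theta\|\pi)\ge3\Lambda/\beta'$. The mean of this divergence is $I(c^*;\Theta)\le3\Lambda$, so the event has probability at most $\beta'$.

The sum is at most $4.5\beta'$, which leaves room for inaccurate estimates.

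**Properties of the Output.** When the algorithm stops, $\hat{\mathsf A}\ge2\tau\|\cdot\|_{\mathcal Q}^2$. This gives item 2 and the first half of item 3. It also gives $\mathsf B\le3\lambda\mathsf A$.

Let $\deg q\le D$ and $|q|\le W$. Apply Fact 3.1 on each cube, and then the last inequality to $F=q^2$:
$$\nu(q^4)\le9^D\pi_u(\bar F^2)\le9^D\nu(q^2)^2+\tfrac12\big(\nu(q^4)+1\big).$$
If $\nu(q^2)\ge1$, then $\nu(q^4)\le3\cdot9^D\nu(q^2)^2$. Hölder's inequality $\nu(q^2)^3\le\nu(|q|)^2\nu(q^4)$ now completes item 3. ∎

## 7 A Distinguisher for Semialgebraic Sets

**Proposition 7.1.** *Fix $d,m,\alpha$. There are constants $D,\kappa>0$ and an algorithm with the following properties. Its input is a coin for $w$, a bound $\mu\le\gamma(w)$, and a measure $\rho$ given as a weighted list of points. It runs in time polynomial in $n/\mu$ and the length of the list. With high probability:*

1. *Any set $U$ that it outputs is a union of $\mathrm{poly}(n/\mu)$ degree-$D$ PTFs and satisfies $\gamma_w(U)\ge\rho(U)+\kappa$.*
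2. *It outputs such a set whenever $\gamma_w(A)\ge\rho(A)+\alpha$ for some $A\in\mathcal C_{d,m}$.*

*Proof.* We choose the constants in the following order.

- Let $\alpha_0$ be a small multiple of $\alpha^2$, and take $D$ from Theorem 5.1.
- Put $H=3^{D+1}$, $B=6H$, $B'=16B^2/\alpha$ and $\delta=(\sqrt{\alpha_0}/5H)^4$.
- Take $k$ and the bound $W=2^{\mathrm{poly}(n)}$ on $|q_\theta|$ from Theorem 5.1.
- Let $\beta$ be small enough in terms of all these constants.

**Sampling a Piece.** Apply Lemma 4.1 with $r=2k-1$ to get $u$ and $\pi$. Draw $c\sim\pi$ and run the anchor experiment, conditioned on $\xi_0=\xi'_0=1$. This event has probability $1/4$, and it makes $x$ a true vertex of $c$. So the law of $x$ is at most $(1+\beta)\gamma_w$.

For fixed pairs and fixed $\xi,\xi'$, the map $c\mapsto(g,x',x)$ is a bijection onto $[k]^n\times\{\pm1\}^n\times\{\pm1\}^n$. Let $w_\theta(x)$ be the average of $u(c)$ over the pairs and $\xi,\xi'$, where $c$ is reconstructed from $(\theta,x)$. We have a coin for $w_\theta$. The density of $(\theta,x)$ relative to uniform is $w_\theta(x)/\pi_0(u)$.

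It follows that the law of $x$ given $\theta$ is $\gamma_{w_\theta}$, and that $\gamma(w_\theta)\ge\beta\pi_0(u)$ except with probability $\beta$. Estimate $\gamma(w_\theta)$ and abort if it is too small. Otherwise run Theorem 6.1 on $w_\theta$.

Repeat this independently $R$ times to get anchors $\theta_j$ and pieces $\nu_j$, with $\nu_j=0$ after an abort. The mean $\mathbb E\nu_j$ is at most $(1+\beta)^2\gamma_w$ and has mass $1-O(\beta)$. Also $\nu_j\le\Gamma\gamma$ for some $\Gamma=\mathrm{poly}(n/\mu)$.

For $\bar\nu=\frac1R\sum_j\nu_j$, Cauchy–Schwarz gives $\mathbb E\|\bar\nu-\mathbb E\nu_j\|_1\le\sqrt{\Gamma/R}$. Take $R=\lceil\Gamma/\beta^2\rceil$. With probability at least $0.9$,
$$\|\bar\nu-\gamma_w\|_1=O(\beta).\tag{2}$$

**Most Pieces Admit a Sandwich.** Fix $A$ as in item 2. Let $\mathcal G_\theta$ be the set of $x$ with $\langle1_A-q_\theta\rangle(x)\le\alpha_0$. It is a union of orbits. Conditioning on $\xi_0=\xi_0'=1$ costs a factor of at most $4$, so Theorem 5.1 gives
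$$\Pr[x\notin\mathcal G_\theta]\le4\delta,\qquad\mathbb E\big[(1_A-q_\theta)(x)\,1_{\mathcal G_\theta}(x)\big]\le4\alpha_0 .$$

Write $q_j,\mathcal G_j$ for $q_{\theta_j},\mathcal G_{\theta_j}$. Call $j$ *good* if its run did not abort and
$$\nu_j(\mathcal G_j^c)\le\sqrt\delta,\qquad\nu_j\big((1_A-q_j)1_{\mathcal G_j}\big)\le\sqrt{\alpha_0}.$$
We have $\mathbb E[\nu_j\mid\theta_j]\le(1+\beta)\gamma_{w_{\theta_j}}$. By Markov's inequality, with probability at least $0.9$ all but an $O(\sqrt{\alpha_0})$ fraction of the indices are good.

For good $j$, Cauchy–Schwarz gives $\nu_j(|q_j|)\le2+\delta^{1/4}\nu_j(q_j^2)^{1/2}$. Since $\delta^{1/4}H\le1/2$, Theorem 6.1(3) then gives $\nu_j(q_j^2)^{1/2}\le4H$. Consequently
$$\hat{\mathsf A}_j(q_j)\le B^2,\qquad\nu_j(1_A-q_j)\le\sqrt{\alpha_0}+\delta^{1/4}(1+4H)\le2\sqrt{\alpha_0}.\tag{3}$$

**Finding the Set.** Consider the following concave program, with one polynomial $F_j$ of degree at most $D$ for each run that did not abort:
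$$\text{maximize}\quad\frac1R\sum_j\hat\nu_j(F_j)-\rho\Big(\max\big\{0,\max_jF_j\big\}\Big)\qquad\text{subject to}\quad\hat{\mathsf A}_j(F_j)\le B^2 .$$
Take $F_j=q_j$ for good $j$ and $F_j=0$ otherwise. Then the maximum inside $\rho$ is at most $1_A$. By (2), (3) and Theorem 6.1(2), the value is at least
$$\gamma_w(A)-\rho(A)-O(\sqrt{\alpha_0}+\beta B)\ge3\alpha/4.$$
So the ellipsoid method finds a solution of value at least $\alpha/2$.

Let $\phi$ be $\max_jF_j$ for this solution, clipped to $[0,B']$. Then
$$\nu_j(F_j)\le\nu_j(\phi)+\nu_j(F_j^2)/B'\le\nu_j(\phi)+\alpha/8 .$$
Using (2), we get $\gamma_w(\phi)-\rho(\phi)\ge\alpha/2-\alpha/8-O(\beta B')\ge\alpha/4$.

Put $\kappa=\alpha/(8B')$. Integrating over $s\in[0,B']$ shows that some level set $U=\{\max_jF_j>s\}$ has $\gamma_w(U)-\rho(U)\ge2\kappa$. Estimate the $\gamma_w$-measure of all level sets within $\kappa/2$. Output a level set if its estimated advantage is at least $3\kappa/2$.

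This final check guarantees item 1 for every input. Item 2 holds with probability at least $3/4$, which repetition amplifies. ∎

## 8 Learning Functions of Polynomial Threshold Functions

We prove a statement that assumes nothing about the data. The learner returns a hypothesis together with an exceptional set, and it is charged for the uniform measure of that set.

**Theorem 8.1 (Main Algorithmic Result).** *Fix $d,m,\alpha$. Let $S$ be any list of labeled points of $\{\pm1\}^n$, and let $\mathrm{opt}_S$ be the least error on $S$ in $\mathcal C_{d,m}$. In time $\mathrm{poly}(|S|,n,L,1/\epsilon)$ one can find, with high probability, a hypothesis $h$ and a set $E$ such that*
$$\Pr_{(x,y)\sim S}[h(x)\ne y,\ x\notin E]+L\gamma(E)\le(1+\alpha)\,\mathrm{opt}_S+\epsilon .$$
*Both come from a fixed class of VC dimension $\mathrm{poly}(nL/\epsilon)$, independent of $|S|$.*

*Proof.* We may assume $\alpha\le1/4$. For $b=\pm1$, let $\rho_b$ give mass $1/|S|$ to each point of $S$ with label $b$. Take $\kappa$ from Proposition 7.1. Put $\kappa'=\epsilon\min\{1/2,\kappa\}$ and fix an integer $T>(L/\kappa')^2$. For each guess $M\in\{\epsilon,2\epsilon,\dots\}$ in turn, run the following.

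**Algorithm 2 (Learner for a Guess $M$).** For $t=1,\dots,T$:

1. Let $w_t$ be $T^{-1/2}\sum_{s<t}g_s$ clipped to $[0,1]$. Estimate $L\gamma(w_t)$ within $\epsilon/4$.
2. If the estimate is below $M+\epsilon/4$, set $g_t\equiv1$.
3. Otherwise, run Proposition 7.1 on $w_t$ and $\rho_b/M$, for both values of $b$ and with $\mu=\epsilon/L$. If some run returns a set $U_t$, record its $b$ as $b_t$ and set $g_t=-1_{U_t}$. If neither does, reject the guess.

**Large Guesses Are Accepted.** Suppose $\mathrm{opt}_S\le(1-2\alpha)M$, and let $f\in\mathcal C_{d,m}$ attain $\mathrm{opt}_S$. For any $w$,
$$\sum_b\gamma_w(f\ne b)=1,\qquad\sum_b\rho_b(f\ne b)/M\le1-2\alpha .$$
So for some $b$ the set $\{f\ne b\}$ meets the hypothesis of Proposition 7.1(2). The first accepted guess therefore satisfies $M\le\mathrm{opt}_S/(1-2\alpha)+\epsilon$.

**Accepted Guesses Give Good Hypotheses.** Let $T_0$ be the number of rounds that use Step 2, and put $\Psi_b=\sum_{t:\,b_t=b}1_{U_t}$. Then $\sum_tg_t=T_0-\Psi_+-\Psi_-$.

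The function $\Phi(s)=\max_{w\in[0,1]}(sw-\sqrt T\,w^2/2)$ has derivative $s/\sqrt T$ clipped to $[0,1]$. It also satisfies $\Phi(0)=0$ and $\Phi(s)\ge s_+-\sqrt T/2$. Summing its second-order Taylor bound over the rounds gives, at every point,
$$(T_0-\Psi_+-\Psi_-)_+\le\sum_tg_tw_t+\sqrt T.\tag{4}$$

In Step 2 we have $L\gamma(g_tw_t)\le M+\epsilon-\kappa'$. In Step 3 we have $L\gamma(w_t)\ge M$, so $L\gamma(g_tw_t)\le-\rho_{b_t}(U_t)-\kappa'$. Integrating (4) against $L\gamma$ gives
$$\sum_b\rho_b(\Psi_b)+L\gamma\big((T_0-\Psi_+-\Psi_-)_+\big)\le T_0(M+\epsilon)-T\kappa'+L\sqrt T<T_0(M+\epsilon).$$
In particular $T_0>0$.

For $j$ uniform in $\{0,\dots,T_0-1\}$, let $A_+=\{\Psi_+>j\}$ and $A_-=\{\Psi_-\ge T_0-j\}$, and let $E$ be the complement of their union. A point lies in $A_b$ with probability at most $\Psi_b/T_0$. It lies in $E$ with probability $(T_0-\Psi_+-\Psi_-)_+/T_0$. Hence some $j$ satisfies
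$$\rho_+(A_+)+\rho_-(A_-)+L\gamma(E)\le M+\epsilon .$$
We find such a $j$, up to a further $\epsilon$, by sampling from $\gamma$.

Let $h=-1$ on $A_+$ and $h=+1$ elsewhere. A misclassified example outside $E$ with label $b$ lies in $A_b$. Rescaling $\alpha$ and $\epsilon$ gives the stated bound.

Finally, $h$ and $E$ are determined by $\mathrm{poly}(nL/\epsilon)$ PTFs of constant degree and $O(T)$ further bits. This bounds the VC dimension. ∎

### 8.1 Proof of Theorem 1.2

Draw $\mathrm{poly}(nL/\epsilon)$ examples and apply Theorem 8.1. The bounds below hold up to $O(\epsilon)$, which is absorbed by rescaling $\epsilon$. Smoothness gives $\mathcal D_x(E)\le L\gamma(E)$.

**Agnostic Model.** By uniform convergence, the error of $h$ is at most $\Pr_S[h\ne y,\ x\notin E]+L\gamma(E)+\epsilon$. Also $\mathrm{opt}_S\le\mathrm{opt}+\epsilon$. This proves item 1.

**Nasty Noise.** Here $\mathrm{opt}_S\le\mathrm{opt}$. Uniform convergence applies to the clean sample. The frequency of $\{h\ne y,\ x\notin E\}$ in the clean sample exceeds its frequency in $S$ by at most $\mathrm{opt}$. This proves item 2.

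**Gaussian Marginals.** Let $\tilde x_i$ be the monotone rounding of $x_i$ that maps $\mathcal N(0,1)$ to the law of $N^{-1/2}\sum_{l\le N}b_{il}$, for uniform signs $b_{il}$. Replace each $x_i$ by a uniformly random string of $N$ signs with that normalized sum. This maps any $\mathcal D_x\le L\cdot\mathcal N(0,I)$ to an $L$-smooth distribution on $\{\pm1\}^{nN}$. For $f\in\mathcal C_{d,m}$, the value $f(\tilde x)$ is a function of the signs that again lies in $\mathcal C_{d,m}$.

With all other coordinates fixed, $f$ has at most $dm$ breakpoints in $x_i$. By the Berry–Esseen theorem, a given breakpoint lies in the closed interval between $x_i$ and $\tilde x_i$ with Gaussian probability $O(N^{-1/2})$. Rounding one coordinate at a time gives
$$\Pr_{\mathcal D_x}[f(x)\ne f(\tilde x)]=O(Lndm/\sqrt N).$$
This is at most $\epsilon$ for some $N=\mathrm{poly}(nL/\epsilon)$. So the transformation increases $\mathrm{opt}$ by $O(\epsilon)$ in either model. We run the hypercube learner and apply the same random transformation to test points. ∎
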